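# Uniqueness and local rigidity of genus-one helicoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every twist angle greater than $\pi$, finite or infinite, there is exactly one embedded genus-one helicoid that contains its axis. These surfaces form a single real-analytic arc, which ends at the nonperiodic genus-one helicoid. The nonperiodic surface is nondegenerate, and it is isolated among all embedded genus-one helicoids, symmetric or not.

## 1. Introduction

### 1.1 Genus-one helicoids

We prove that the embedded genus-one helicoids of Weber, Hoffman and Wolf [WHW] are unique at every twist angle. We also prove that the nonperiodic one cannot be perturbed, even by giving up its symmetries.

Let $H=\{(-\rho\sin t,\rho\cos t,t):\rho,t\in\mathbf R\}$ be the helicoid and let $Z$ be its axis. Let $\sigma_k$ be the screw motion that turns through $2\pi k$ about $Z$ and rises by $2\pi k$.

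**Definition 1.** For $0<k<\infty$, a *genus-one helicoid of twist $k$* is a connected, properly embedded, $\sigma_k$-invariant minimal surface $M$ such that $M/\sigma_k$ is a twice-punctured torus with ends asymptotic to those of $H/\sigma_k$. A *genus-one helicoid of twist $\infty$* is a properly embedded minimal once-punctured torus asymptotic to $H$.

The main theorem of [WHW] provides, for every $k>1$, such a surface containing $Z$ and two horizontal lines, and it obtains a surface of twist $\infty$ as a limit. The argument covers all $k>1/2$. It produces a continuous path of surfaces, but does not show that $k$ is monotone along the path or that there are no other solutions.

### 1.2 The main theorems

**Theorem 1.** *Let $0<k\le\infty$. A genus-one helicoid of twist $k$ that contains $Z$ exists if and only if $k>1/2$. It is unique up to a rigid motion.*

We call this surface $\mathcal H_k$. Its Weierstrass data are written down in Section 2.3 in terms of two numbers $S$ and $a$.

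**Theorem 2.** *The parameters $S$ and $a$ of $\mathcal H_k$ are real-analytic functions of $k^{-2}\in[0,4)$. In particular, the Weierstrass immersion of $\mathcal H_k$ converges to that of $\mathcal H_\infty$ on compact subsets of the punctured torus, with error $O(k^{-2})$.*

The third theorem assumes neither lines nor symmetries.

**Theorem 3.** *The full period problem for genus-one helicoids of twist $\infty$ is nondegenerate at $\mathcal H_\infty$. Consequently, if genus-one helicoids $M_n$ of twist $\infty$ converge to $\mathcal H_\infty$ smoothly on compact sets with multiplicity one, then $M_n$ is congruent to $\mathcal H_\infty$ for all large $n$.*

#### 1.2.1 The place of these results in the global theory

The existence and nonexistence assertions of Theorem 1 are known, and we quote them. Hoffman and White [HW1, Theorem 1.2] proved that for every $k\in(1/2,\infty]$ there is a genus-one helicoid of twist $k$ containing $Z$ and a horizontal line. They also proved [HW2, Theorem 3.4] that for $k\le 1/2$ there is none that contains $Z$ and a ruling of $H$ at height $0$ and has its part in $|x_3|<\pi k$ bounded by two rulings of $H$.

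Uniqueness was known for two values of $k$. For $k=1$ it is due to Karcher and Weber (see [WHW]) and to Ferrer and Martín [FM]; see also [AFM]. For $k=\infty$ it was conjectured in [WHW] and recently proved, with computer assistance, by Ji, Liu, Xie and Yang [JLXY]. The remaining values were left open in [HW1]. Our proof treats all $k$ at once and uses no numerical computation.

Every properly embedded minimal surface of genus one with one end is similar to a genus-one helicoid of twist $\infty$ [BB1, MP], and it admits a half-turn about a normal line [BB2]. It is expected to be similar to $\mathcal H_\infty$. **We do not prove this global statement.** Theorem 3 is its local form. As recorded in [JLXY, Section 1], Pérez's 2026 ICM lecture lists even the local uniqueness of helicoids of positive genus as open. The proof of Theorem 3 takes one numerical input from [JLXY], the values of $S$ and $a$ for $\mathcal H_\infty$.

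### 1.3 The ideas behind the proofs

Embeddedness fixes a turning number, and this leaves a two-parameter family of Weierstrass data. The vertical period vanishes along a connected curve in that family. On this curve a complex period $W$ lies in the lower half-plane, and the horizontal period vanishes exactly when $W$ is imaginary. We show that $\arg W$ has no critical point on the curve.

To do so, we differentiate at a fixed value of the Gauss map. A variation that preserves $\arg W$ can be integrated to an explicit elliptic function. The variation of the vertical period then becomes the integral of a function of one sign.

Integrating variations in this way comes from the theory of Jacobi fields of Montiel and Ros [MoR] and Ejiri and Kotani [EK]. It is also close to the period-preserving flows of Grinevich and Schmidt [GS]. The rhombic model is that of [WHW], and our variation corresponds to moving the cone point in their slit model.

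Theorem 3 requires a second determinant, which we estimate by means of a linear differential equation for $W$. Behind that equation is Bobenko's description [Bo] of the data by Baker–Akhiezer functions.

### 1.4 An outline of the paper

Section 2 introduces the model data. Section 3 shows that every surface containing $Z$ has such data. Section 4 studies the periods, and Section 5 proves Theorems 1 and 2. Section 6 proves Theorem 3.

## 2. Weierstrass data on rhombic tori

### 2.1 General background

Let $g$ be the stereographic projection of the Gauss map and $dh$ the height differential. Put $dw=i\,dh$ and $L=\log g=s+i\theta$. The Weierstrass representation reads
$$x_1+ix_2=\frac i2\left(\int g\,dw+\overline{\int g^{-1}dw}\right),\qquad x_3=\operatorname{Im}\int dw. \tag{1}$$
The helicoid $H$ has $g=e^w$.

We use the following standard description of the ends. It is due to Meeks and Rosenberg [MR] for $k<\infty$, and to Bernstein and Breiner [BB1] for $k=\infty$. The surface $M/\sigma_k$ (or $M$, if $k=\infty$) is conformally a compact torus $\Sigma$ with the ends removed. The forms $dw$ and $dL$ are meromorphic on $\Sigma$. At the ends, $dw$ has simple poles with residues $\pm k$ if $k<\infty$, and a double pole without residue if $k=\infty$. In both cases $dL-dw$ is holomorphic at the ends.

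The zeros of $dw$ are the points with vertical normal.

### 2.2 The rhombic torus

For $S>0$, let $\Lambda$ be the lattice generated by $\pi\pm iS$, and let $\Sigma_S=\mathbf C/\Lambda$. Write $z=x+iy$. The real and imaginary axes project to two circles, which cut $\Sigma_S$ into the rectangle
$$\Omega=(0,\pi)\times(0,S)$$
and its mirror image. The half-turn $r(z)=\pi+iS-z$ preserves $\Omega$. Let $\gamma$ be a path in $\Omega$ from $0$ to $\pi+iS$. It closes up in $\Sigma_S$, and $\gamma,\bar\gamma$ form a homology basis.

Let $\zeta$ be the Weierstrass function of $\Lambda$. Define $F(z)=\zeta(z-\pi)+\zeta(\pi)+Cz$, choosing $C$ so that the quasi-periods along $\pi+iS$ and $\pi-iS$ agree. By Legendre's relation,
$$F(z+\pi\pm iS)=F(z)+\pi/S .$$
The function $F$ is odd and real on the real axis. Its poles are simple, with residue $1$, and lie at $\pi+\Lambda$. Its imaginary part is doubly periodic and even in $x$. For $|y|<S$,
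$$F(z)=\frac zS-\frac12\tan\frac z2+\sum_{n\ge1}\frac{2q^n}{1-(-q)^n}\sin nz,\qquad q=e^{-S}, \tag{2}$$
as one checks by comparing the boundary values of the imaginary parts.

The derivative $f=F'$ is an even elliptic function of degree two. It decreases from $f(0)$ to $-\infty$ on $[0,\pi)$, and increases from $f(0)$ to $+\infty$ on the segment $[0,iS)$. Hence it is real only on the two circles, and $\operatorname{Im}f<0$ in $\Omega$.

Any even elliptic function of degree two that is real on the real axis is a real Möbius transform of $f$. So its imaginary part has a fixed sign in $\Omega$, namely the sign of its derivative along $(0,\pi)$.

### 2.3 The model data and the period conditions

Fix $k\in(0,\infty]$, with $1/\infty=0$. Let $a>0$ satisfy $a<b$, where $b=\pi-a/k$. Define
$$w_0(z)=a\int_{-1}^1F(z+at/k)\,dt,\qquad \varphi(z)=\frac{2\pi a}{S}-a\int_{-1}^1F(z+\pi+at)\,dt,$$
and
$$L=w_0+\varphi,\qquad g=e^L,\qquad w=w_0-w_0'(a)\,z,\qquad v=w'. \tag{3}$$
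The function $w_0$ is defined off the translates of the *slit* $[b,2\pi-b]$, which is a point if $k=\infty$. The function $\varphi$ is defined off the translates of $[-a,a]$. Both are odd, and $L$ is periodic.

The derivatives $w_0'$ and $\varphi'$ are even elliptic functions of degree two. The first has residues $\pm k$ at $\pm b$, or equals $2af$ if $k=\infty$. The second has residues $\pm1$ at $\pm a$. Thus $g$ is single-valued on the slit torus, with a simple zero at $a$, a simple pole at $-a$, and $g(-z)=1/g(z)$.

The boundary values on the bottom edge of $\Omega$ are as follows.

| | $(0,a)$ | $(a,b)$ | $(b,\pi)$ |
|---|---|---|---|
| $\operatorname{Im}w_0$ | $0$ | $0$ | $-\pi k$ |
| $\operatorname{Im}\varphi$ | $\pi$ | $0$ | $0$ |

The last column is absent if $k=\infty$. The half-turn $r$ changes the signs of $\operatorname{Im}w_0$, $\operatorname{Im}\varphi$ and $L$. We have
$$\int_\gamma dw_0=\frac{2\pi a}{S},\qquad \int_\gamma d\varphi=-\frac{2\pi a}{S}-2\pi i. \tag{4}$$

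Put
$$D=\int_\gamma dw=\frac{2\pi a}S-w_0'(a)(\pi+iS),\qquad W=\int_\gamma g\,dw .$$
The symmetry $r$ gives $\int_\gamma g^{-1}dw=W$. By (1), the image of $\gamma$ closes up exactly when
$$\operatorname{Im}D=0,\quad\text{that is,}\quad w_0'(a)=0, \tag{V}$$
and
$$\operatorname{Re}W=0. \tag{H}$$

**Lemma 1.**

*(i) $\operatorname{Im}w_0'<0$ and $\operatorname{Im}\varphi'<0$ in $\Omega$.*

*(ii) In the half $y<S/2$ of $\Omega$, we have $\operatorname{Im}w_0<0$ where $x\ge\pi/2$, and $\operatorname{Im}\varphi>0$ where $x\le\pi/2$.*

*(iii) The zero set of $\theta=\operatorname{Im}L$ in $\Omega$ is an arc $B$, which is a graph over $0<y<S$. It joins a point $\beta\in(a,b)$ to $r(\beta)$, and $s=\operatorname{Re}L$ is strictly increasing along it.*

*Proof.* (i) The principal parts show that $w_0'$ and $\varphi'$ decrease along $(0,\pi)$, away from their poles. Now apply the last paragraph of Section 2.2.

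(ii) Consider $U(z)=\operatorname{Im}F(z)+\operatorname{Im}F(z+\pi)$ on the cylinder $0<y<S/2$, $x\in\mathbf R/2\pi\mathbf Z$. It vanishes on $y=S/2$, because $\operatorname{Im}F$ is odd under $r$ and even in $x$. It vanishes on $y=0$ except at the poles, and it is negative just above each pole. By the maximum principle, $U<0$.

Evenness in $x$ gives
$$\operatorname{Im}F(\tfrac\pi2+\tau+iy)+\operatorname{Im}F(\tfrac\pi2-\tau+iy)=U(\tfrac\pi2+\tau+iy)<0$$
for real $\tau$, and the same inequality holds with $3\pi/2$ in place of $\pi/2$. Integrating in $\tau$ proves (ii) on the line $x=\pi/2$. By (i), both $\operatorname{Im}w_0$ and $\operatorname{Im}\varphi$ decrease in $x$, and (ii) follows.

(iii) Both $\operatorname{Im}w_0$ and $-\operatorname{Im}\varphi$ are averages of horizontal translates of $2a\operatorname{Im}F$, and both are even in $x$. So $\theta$ has mean zero on each horizontal segment of $\Omega$. By (i), $\partial_x\theta=\operatorname{Im}L'<0$, so $\theta$ has exactly one zero on each segment.

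In $\Omega$, the function $\theta$ is positive near each point of $[0,a]$ and negative near each point of $[b,\pi]$. On $(a,b)$ it vanishes, and there $L'$ decreases from $+\infty$ to $-\infty$. Hence $B$ begins at the unique zero $\beta$ of $L'$ in $(a,b)$. By symmetry it ends at $r(\beta)$. Along $B$ we have $dz=ds/L'$, so $dy/ds=\operatorname{Im}(1/L')>0$. ∎

## 3. The Weierstrass data of a surface containing the axis

**Proposition 1.** *Let $M$ be a genus-one helicoid of twist $k$ that contains $Z$. After a rigid motion, $M$ has the data (3) for some $(S,a)$ satisfying (V) and (H).*

*Proof.* In this proof $dw$, $dL$ and $v=dw/dz$ refer to $M$, until they have been identified with the model.

*Step 1: the torus and the special points.* By Schwarz reflection, the half-turn about $Z$ induces an anticonformal involution $j$ of $\Sigma$. It preserves height, so its fixed points away from the ends lie on $Z$. Its fixed set is therefore a single circle. This circle contains the end if $k=\infty$; otherwise $j$ exchanges the two ends.

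It follows that $\Sigma=\Sigma_S$ for some $S$, with $j(z)=-\bar z$. After a translation in the imaginary direction, the ends are real points $\pm b$, with $b=\pi$ if $k=\infty$.

The normal is horizontal along $Z$. So the two zeros of $dw$ are simple, and are of the form $z_0$ and $-\bar z_0$. Abel's theorem gives $2i\operatorname{Im}z_0\in\Lambda$. Thus, modulo $\Lambda$, they are real points $\pm a$. Replacing $z$ by $z+\pi$ if necessary, we have $0<a<b\le\pi$.

Replacing $z$ by $-z$ if necessary, we arrange the following. If $k<\infty$, the residue of $dw$ at $b$ is $+k$, and we put $c=k(\pi-b)$. If $k=\infty$, then $v\sim-2c(z-\pi)^{-2}$ with $c>0$.

The involution $j$ preserves $x_3$ and $\theta$ and changes the sign of $s$. So $dL$ has residues $\pm\varepsilon$ at $\pm a$, where $\varepsilon\in\{1,-1\}$. Comparing principal parts gives
$$dw=d\tilde w_0+C_1\,dz,\qquad dL-dw=\varepsilon\,d\varphi+C_2\,dz,$$
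where $\tilde w_0$ is $w_0$ with $c$ in place of $a$. The constants $C_1,C_2$ are real because of $j$.

In particular, $x_3$ and $\theta$ are constant on each real interval between special points. So $(-b,b)$ parametrizes a complete horizontal line $\ell$, which we place at height $0$.

*Step 2: $C_1=0$.* If $k=\infty$, this holds because $x_3$ is single-valued.

Suppose $k<\infty$. The function $v$ decreases on $(0,b)$ and vanishes at $a$. It is therefore positive at $0$, and hence on the whole imaginary axis. The segment from $0$ to $2iS$ covers $Z/\sigma_k$ once, so $x_3$ increases along it by $2\pi k$. By the table of boundary values, the increase is $2\pi k+2C_1S$. Hence $C_1=0$.

We now have $x_3=\operatorname{Im}\tilde w_0$ in $\Omega$, and $\gamma$ lifts to a closed curve on $M$.

*Step 3: a turning number.* In $\Omega$ we have $\partial_xx_3=\operatorname{Im}v<0$. The height is positive on the left side of $\Omega$ and negative on the right side. In $\Omega$ it is positive near each point of $[0,a)$ and negative near each point of $(a,\pi]$. So its zero set in $\Omega$ is an arc $A$ from $a$ to $r(a)\equiv-a$, perpendicular to the boundary at these two saddle points.

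Because $M$ is embedded, the image of $A$ is a simple arc in the plane $x_3=0$ that meets $\ell$ only at its endpoints, and meets it there at right angles. The tangent of this arc therefore turns through $\pm\pi$.

To find the sign, orient $\ell$ by increasing $x$, so that the arc ends behind its starting point. If $\varepsilon=-1$, the normal at $a$ points up and vertical projection preserves orientation near $a$. The arc then leaves $\ell$ to the left and turns through $+\pi$. If $\varepsilon=1$, it leaves to the right and turns through $-\pi$. The horizontal part of the surface normal is normal to the arc, so $\theta$ changes by $-\varepsilon\pi$ along $A$.

Deform $\gamma$ so that it follows the bottom edge, then $A$, then the top edge, with small quarter circles at $a$ and $r(a)$. Each quarter circle contributes $-\varepsilon\pi/2$ to the change in $\theta$. Since $|g|$ is single-valued,
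$$\int_\gamma dL=-2\pi i\varepsilon .$$

*Step 4: conclusion.* By (4), the same integral equals
$$\frac{2\pi(c-\varepsilon a)}S-2\pi i\varepsilon+C_2(\pi+iS).$$
Hence $C_2=0$ and $c=\varepsilon a$. As $c>0$, we get $\varepsilon=1$ and $c=a$.

So $dw$ and $dL$ are those of (3). The Gauss map is a constant multiple of the model $g$, and both have modulus one on the imaginary axis. A rotation about $Z$ makes them equal. Conditions (V) and (H) hold because $\gamma$ lifts to a closed curve. ∎

**Remark 1.** For $k<\infty$, the segment $(b,2\pi-b)$ parametrizes a second horizontal line. The maximum principle gives $|x_3|<\pi k$ in $\Omega$. So the part of $M$ in $|x_3|<\pi k$ is bounded by two lines. All these horizontal lines are rulings of the asymptotic helicoid.

## 4. The period problem

### 4.1 The vertical period

**Lemma 2.** *There is $S_0>0$ such that (V) has a solution if and only if $S<S_0$. For such $S$ the solution $a=a(S)$ is unique and depends analytically on $S$.*

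*Proof.* We have
$$\frac{w_0'(a)}a=\int_{-1}^1f\big(a(1+t/k)\big)\,dt .$$
Since $xf'(x)<0$ for $0<|x|<\pi$, this quantity has negative derivative in $a$. It tends to $2f(0)$ as $a\to0$. It tends to $-\infty$ as $a(1+1/k)\to\pi$, because $f$ has a double pole at $\pi$. So there is exactly one solution if $f(0)>0$, and none otherwise.

By (2),
$$f(0)=\frac1S-\frac14+\sum_{n\ge1}\frac{2nq^n}{1-(-q)^n}.$$
Each term of the sum increases with $q$. Hence $f(0)$ decreases strictly from $+\infty$ to $-1/4$ as $S$ runs through $(0,\infty)$. Let $S_0$ be its zero. ∎

### 4.2 The sign of $\operatorname{Im}W$

**Lemma 3.** *If (V) holds, then $\operatorname{Im}W<0$.*

*Proof.* Deform $\gamma$ so that it runs along the bottom edge to $\beta$, along $B$, and then along the top edge. The form $g\,dw$ is real on the two horizontal pieces.

By (V), $x_3=\operatorname{Im}w_0$, which vanishes at both ends of $B$. On $B$ we have $g=e^s$, and the symmetry $r$ shows that $x_3$ is an odd function of $s$. Therefore
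$$\operatorname{Im}W=\int_Be^s\,dx_3=-\int_Bx_3\,e^s\,ds=-\int_Bx_3\sinh s\,ds .$$

Take a point of $B$ with $y<S/2$, so that $s<0$. If $x\ge\pi/2$, then $x_3<0$ by Lemma 1(ii). If $x\le\pi/2$, then $\theta=0$ gives $x_3=-\operatorname{Im}\varphi$, which is negative by the same lemma. Thus $x_3\sinh s>0$ on the lower half of $B$, and by symmetry on the upper half. ∎

### 4.3 Variations that preserve $\arg W$

Fix $k$ and any admissible $(S,a)$, not necessarily satisfying (V). A dot denotes the derivative along a real vector $(\dot S,\dot a)$, taken at fixed $z$.

**Lemma 4.** *Suppose that $(\dot S,\dot a)\neq0$ and that $\dot W=\lambda W$ with $\lambda$ real. Put*
$$\eta=\dot w-\frac{w'}{L'}\dot L-\lambda w .$$
*Then $d\eta$ is a meromorphic form on $\Sigma_S$, with period $\dot D-\lambda D$ along $\gamma$ and the conjugate period along $\bar\gamma$. There are constants $c_0$ and $c_1\ne0$, and an elliptic function $N$ holomorphic at the ends, such that*
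$$2\,d\eta=dN+\Big(c_0+\frac{c_1}v\Big)dL. \tag{5}$$

*Proof. Step 1: the poles of $\eta$.* The residues of $dw$ and $dL$ do not depend on $(S,a)$. So $\dot w$ and $\dot L$ are odd meromorphic functions on $\mathbf C$. Put
$$\xi=\dot L/L',\qquad \eta_0=\dot w-\xi w'.$$
Thus $\eta_0$ is the derivative of $w$ at a fixed value of $g$, and $\eta=\eta_0-\lambda w$.

Differentiating $L(z+\omega)=L(z)$ for $\omega\in\Lambda$ gives
$$\xi(z+\omega)=\xi(z)-\dot\omega. \tag{6}$$
Differentiating $w(z+\pi+iS)=w(z)+D$ then gives $\eta_0(z+\pi+iS)=\eta_0(z)+\dot D$, and similarly for $\pi-iS$. This proves the first assertion.

We record three local facts.

(a) The function $\xi$ is holomorphic at the poles of $L'$. Since $w-L$ is holomorphic at the ends, so is $\eta_0=(\dot w-\dot L)-\xi(w'-L')$.

(b) At $\pm a$, the function $\eta$ is holomorphic and $d\eta=0$. Indeed, near $a$ the function $g$ is a local coordinate, and $w=w(a)+O(g^2)$ for all values of the parameters. The case of $-a$ follows by oddness.

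(c) All other poles of $\eta_0$ are at zeros of $L'$, and $\eta\,dL$ is holomorphic there.

*Step 2: $g\,d\eta$ is exact on the slit torus.* A direct computation gives
$$g\,d\eta_0=(gw')^{\textstyle\cdot}\,dz-d(\xi gw').$$
Integrate from a generic point $z_0$ to $z_0+\omega$, where $\omega=\pi+iS$. By (6), the last term contributes $\dot\omega\,(gw')(z_0)$. This is exactly the contribution of the moving endpoint to $\dot W$. Hence $\int_\gamma g\,d\eta=\dot W-\lambda W=0$. The period along $\bar\gamma$ is the conjugate, so it also vanishes.

By (b), $g\,d\eta$ is holomorphic at $\pm a$. By (c) and the identity $g\,d\eta=d(g\eta)-\eta\,dg$, it has no residues at the zeros of $L'$. So it has a meromorphic primitive on the slit torus, which we write as $gu$. Then
$$du+u\,dL=d\eta. \tag{7}$$
We may still add a multiple of $1/g$ to $u$.

*Step 3: $u$ can be chosen elliptic and holomorphic at the ends.* By (a), near each end we have $d\eta=\mu\,dL$ with $\mu$ holomorphic.

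Suppose $k<\infty$. Near $b$, choose a coordinate $t$ with $dL=k\,dt/t$, and write $\mu=\sum\mu_nt^n$. Then (7) has the holomorphic solution $\sum k\mu_nt^n/(n+k)$. Choose $u$ to agree with it near $b$.

By (7) and (c), $u$ continues meromorphically across the open slit from either side. The two continuations agree near $b$, hence along the whole slit. So $u$ is single-valued near $-b$. There, in a coordinate with $dL=-k\,dt/t$, its Laurent coefficients satisfy $(1-n/k)u_n=\mu_n$. Hence $u_n=0$ for $n<0$.

Suppose $k=\infty$. Near the end, $1/L$ is a coordinate, and $u=\sum_{n\in\mathbf Z}u_nL^n$. Equation (7) gives $(n+1)u_{n+1}+u_n=0$ for $n\ge1$. Thus $\sum_{n\geq1}u_nL^n=u_1(1-1/g)$. Adding $u_1/g$ to $u$ makes it holomorphic at the end.

*Step 4: the formula.* Put $R(z)=u(z)+u(-z)$ and $N(z)=u(z)-u(-z)$. Adding and subtracting (7) and its pullback by $z\mapsto-z$ gives
$$dR+N\,dL=0,\qquad dN+R\,dL=2\,d\eta .$$

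At a zero of $L'$, the form $d(g(u-\eta))=-\eta\,dg$ is holomorphic, so $u-\eta$ is holomorphic. As $d\eta$ is the differential of an odd function, the poles cancel in $R$. At $\pm a$ the function $gu$ is holomorphic, so $u$ has at most a simple pole at $a$ and no pole at $-a$.

Thus $R$ is an even elliptic function whose only possible poles are simple ones at $\pm a$. Hence $R=c_0+c_1/v$, which proves (5).

*Step 5: $c_1\neq0$.* Suppose that $c_1=0$. Then $N=0$ and $2\,d\eta=c_0\,dL$. Comparing at $a$ gives $c_0=0$, so $d\eta_0=\lambda\,dw$. Comparing at an end gives $\lambda=0$. Since $\eta_0$ is odd, $\eta_0=0$.

Now $\xi=\dot L/L'=\dot w/w'$. The first expression is holomorphic except at the zeros of $L'$, and the second is holomorphic at those points. So $\xi$ is entire, and by (6) its derivative is constant. Taking $\omega=2\pi$ in (6) shows that this constant is zero. As $\xi$ is odd, $\xi=0$.

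Then (6) gives $\dot S=0$. Also $\dot L=0$, and $\dot L$ has residue $-\dot a$ at $a$, so $\dot a=0$. This contradicts the hypothesis. ∎

**Proposition 2.** *Under the hypotheses of Lemma 4, $\operatorname{Im}(\dot D-\lambda D)\ne0$.*

*Proof.* The arc $\bar B$, traversed backwards and followed by $B$, is a closed curve in the slit torus homologous to $\gamma-\bar\gamma$. Integrate (5) over it. The poles of $d\eta$ and $dN$ on this curve have no residues and can be avoided by small detours.

On $B$ the form $dL=ds$ is real, so the term in $c_0$ cancels. We obtain
$$2\operatorname{Im}(\dot D-\lambda D)=c_1\int_B\operatorname{Im}\frac1v\,ds .$$
The integral is positive by Lemma 1(i) and (iii). ∎

## 5. The proofs of Theorems 1 and 2

*Proof of Theorem 1.* Consider $W$ along the curve $S\mapsto(S,a(S))$, $0<S<S_0$, of Lemma 2. By Lemma 3, $\arg W$ is a well-defined analytic function on this curve, with values in $(-\pi,0)$.

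If its derivative vanished at some point, we would have $\dot W=\lambda W$ there, with $\lambda$ real. But $\operatorname{Im}D=0$ along the whole curve, so $\operatorname{Im}(\dot D-\lambda D)=0$. This contradicts Proposition 2.

Hence $\arg W$ is strictly monotone, and takes the value $-\pi/2$ at most once. So (V) and (H) have at most one common solution, and uniqueness follows from Proposition 1.

Existence for $k>1/2$ is the theorem of [WHW] and [HW1] quoted in Section 1.2.1. Nonexistence for $k\le1/2$ follows from Remark 1 and the theorem of [HW2] quoted there. ∎

*Proof of Theorem 2.* At a solution of (V) and (H) we have
$$\frac{\partial(\operatorname{Im}D,\operatorname{Re}W)}{\partial(S,a)}\neq0. \tag{8}$$
Indeed, $W$ is nonzero and imaginary, so a vector in the kernel satisfies $\dot W=\lambda W$ with $\lambda$ real. It also satisfies $\operatorname{Im}(\dot D-\lambda D)=0$. By Proposition 2 it is zero.

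The integral defining $w_0$ is an even analytic function of $1/k$. So $D$ and $W$ are analytic in $(S,a,k^{-2})$, including at $k^{-2}=0$. The implicit function theorem gives a local analytic branch of solutions through the parameters of each $\mathcal H_k$. Since (V) and (H) have only one common solution for each $k$, this branch consists of the parameters of the neighboring surfaces. The last assertion follows from (1) and (3). ∎

## 6. Deformations without symmetry

In this section $k=\infty$, and $(S_*,a_*)$ are the parameters of $\mathcal H_\infty$.

### 6.1 The full period problem

The data (3) depend holomorphically on $(S,a)$, so they are defined for complex parameters near $(S_*,a_*)$. We show in Section 6.4 that every nearby genus-one helicoid has such data.

Write the periods of $dw$ along $\pi\pm iS$ as $D_1\pm iD_2$, and those of $g\,dw$ as $W_1\pm iW_2$. The four functions $D_j,W_j$ are holomorphic. For real parameters they are the real and imaginary parts of $D$ and $W$. The map $z\mapsto-z$ shows that $g^{-1}dw$ and $g\,dw$ have the same periods. By (1), all periods of the surface vanish exactly when
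$$\operatorname{Re}D_2=\operatorname{Re}W_1=0,\qquad \operatorname{Im}D_1=\operatorname{Im}W_2=0. \tag{9}$$

These are four real equations in four real unknowns. *Nondegeneracy* in Theorem 3 means that their differential at $(S_*,a_*)$ is invertible.

At a real point this differential splits into two blocks, one for real variations and one for imaginary variations. The first block is invertible by (8). The second is invertible by the following result, which concerns real parameters only.

**Proposition 3.** *At $(S_*,a_*)$, we have $\partial(D_1,W_2)/\partial(S,a)\ne0$.*

We prove this in the next two subsections.

### 6.2 Two tangent directions

Put
$$V(z)=f(z)-f(a),\qquad m=F(a)-af(a),$$
$$p=-f'(a),\qquad p_1=-f''(a),\qquad p_2=-f'''(a).$$
Then $dw=2aV\,dz$. Comparing principal parts and using the values at $\pi$ or the parity, we find
$$L'=2aV-2m-\frac pV,\qquad \partial_aL=-\frac{V'}V. \tag{10}$$
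The differential equation of $f$ takes the form
$$V'^2=p^2-2p_1V+\frac{p_2}pV^2-4V^3,\quad\text{whence}\quad \Big(\frac{V'}V\Big)'=-\frac{p^2}{V^2}+\frac{p_1}V-2V. \tag{11}$$

*The first direction.* At $(S_*,a_*)$, choose a nonzero real vector with $\dot W_1=0$. It satisfies the hypothesis of Lemma 4, with $\lambda=\dot W_2/W_2$. Write $c_0+c_1/v=c(\varrho-1/V)$, where $c\neq0$. By (10) and (11),
$$\Big(\varrho-\frac1V\Big)L'+\frac1p\Big(\frac{V'}V\Big)'=2\Big(a\varrho-\frac1p\Big)V-2(a+m\varrho)+\frac{2m+p_1/p-\varrho p}{V}.$$
The left side of (5) has no residue at $a$. Therefore
$$\varrho=\frac{2m+p_1/p}{p}.$$

Comparing the double poles of (5) at the end gives $-2\lambda=c\varrho$. We shall see that $\varrho>0$. So $c$ is real, and we may scale the vector so that $c=-2$ and $\lambda=\varrho$. Integrating (5) along $\gamma$ now gives
$$\dot D=\frac D{ap}+2(a+m\varrho)(\pi+iS).$$
At the solution, $f(a)=0$ and $D=2\pi a/S$. Hence
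$$\frac{\dot W_2}{W_2}=\varrho,\qquad \frac{\dot D_1}{D_1}=\frac1{ap}+S\Big(1+\frac{m\varrho}a\Big). \tag{12}$$

*The second direction* is $\partial_a$. Since $D_1=2\pi a(1/S-f(a))$, at the solution we have
$$\frac{\partial_aD_1}{D_1}=\frac1a+Sp. \tag{13}$$
To differentiate $W_2$, introduce
$$\Phi=g\Big(\frac{p-V'}V-\frac{p_1}p\Big),$$
which is holomorphic on the punctured torus. Using (10), (11) and $\partial_aV=p$, one computes
$$\partial_a\Big(\frac{a\,gV}p\Big)=\frac{\Phi'+2m\Phi}{2p},\qquad \partial_a(p\,\Phi)=-4p\,gV .$$

Fix $S=S_*$, and for $0<a\le a_*$ define
$$P=-\frac{W_2}{2Sp},\qquad Q=-\frac p{2S}\operatorname{Im}\int_\gamma\Phi\,dz .$$
Integrating the last two identities along $\gamma$ gives
$$\frac{dP}{da}=\frac{2m}{p^2}\,Q,\qquad \frac{dQ}{da}=-\frac{2p^2}a\,P. \tag{14}$$

Put $\kappa=-f''(0)/2$, and move $\gamma$ off the point $0$. As $a\to0$, we have $g\to1$ and $p\Phi\to-2\kappa$ uniformly on $\gamma$, and $p/a\to2\kappa$. Thus
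$$P\to\frac{f(0)}{2\kappa},\qquad Q\to\kappa. \tag{15}$$
Finally, by (14),
$$\frac{\partial_aW_2}{W_2}=\frac{p_1}p+\frac{2m}{p^2}\,\frac QP. \tag{16}$$

### 6.3 The estimate

By [JLXY, Theorem 1.5], the surface $\mathcal H_\infty$ is defined on $\mathbf C/(2\mathbf Z+(1+it_0)\mathbf Z)$, with its end at $0$ and its vertical normals at $\pm a_0$, where
$$t_0=0.866227694\ldots,\qquad a_0=0.593686096\ldots$$
The imaginary axis corresponds to $Z$. In our coordinate this gives
$$S_*=\pi t_0=2.721334\ldots,\qquad a_*=\pi(1-a_0)=1.276472\ldots$$

Insert these values in (2) and its derivatives. Here $q<0.066$, and the terms with $n\ge8$ contribute less than $10^{-6}$ to each quantity below. With errors smaller than $3\cdot10^{-5}$, we get
$$f(0)=0.26018,\quad \kappa=0.16806,\quad p=0.42116,\quad p_1=0.48101,\quad m=0.22073, \tag{17}$$
where the last three are evaluated at $a_*$.

**Lemma 5.** *At $a=a_*$ we have $0<P<1$ and $Q>0.008$.*

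*Proof.* Use $t=f(0)-f(a)$ as the variable, so that $dt=p\,da$. It runs from $0$ to $t_*=f(0)<0.2603$.

The differential equation of $f$ gives $p^2=4t\,\Pi(t)$, where $\Pi$ is a monic quadratic with $\Pi(0)=\kappa$. By (17), both $\Pi(0)$ and $\Pi(t_*)=p(a_*)^2/4t_*$ lie in $[0.168,0.171]$. On $[0,t_*]$, the function $\Pi$ lies below its chord by at most $t_*^2/4<0.017$. So
$$0.151\le\Pi\le0.171 .$$

From $da=dt/(2\sqrt{t\,\Pi})$ and $m=\int_0^ta\,dt$, we get
$$\sqrt{t/0.171}\le a\le\sqrt{t/0.151},\qquad 0<m\le\tfrac23\,t^{3/2}/\sqrt{0.151}.$$
In the variable $t$, the system (14) becomes
$$\frac{dP}{dt}=\frac{2m}{p^3}\,Q,\qquad\frac{dQ}{dt}=-\frac{2p}a\,P,$$
and its coefficients satisfy
$$0<\frac{2m}{p^3}\le7.31,\qquad 0.604\le\frac{2p}a\le0.684 .$$
By (15) and (17), the initial values satisfy $0.773\le P(0)\le0.775$ and $0.168\le Q(0)\le0.1681$.

On the largest initial subinterval of $[0,t_*]$ where $Q>0$, successive integrations give
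$$\begin{aligned}
P&\ge0.773,\\
Q&\le0.1681-0.466\,t,\\
P&\le0.775+1.229\,t-1.70\,t^2<1,\\
Q&\ge0.168-0.684\,(0.775\,t+0.615\,t^2-0.566\,t^3)>0.008 .
\end{aligned}$$
The last line shows that this subinterval is all of $[0,t_*]$. ∎

*Proof of Proposition 3.* By (17), we have $p_1/p>1.141$ and $2m/p^2>2.48$. So (16) and Lemma 5 give $\partial_aW_2/W_2>1.16$.

By (12), (13) and (17),
$$0<\frac{\dot W_2}{W_2}=\varrho<3.763,\qquad \frac{\dot D_1}{D_1}>6.34,\qquad 0<\frac{\partial_aD_1}{D_1}<1.931 .$$
Therefore
$$\frac{\partial_aW_2}{W_2}\,\frac{\dot D_1}{D_1}-\frac{\partial_aD_1}{D_1}\,\frac{\dot W_2}{W_2}>1.16\cdot6.34-1.931\cdot3.763>0.08 .$$
Thus $dD_1$ and $dW_2$ are linearly independent. ∎

### 6.4 The proof of Theorem 3

Nondegeneracy follows from (8) and Proposition 3. By the inverse function theorem, $(S_*,a_*)$ is an isolated solution of (9). It remains to show that the surfaces $M_n$ give solutions of (9) that converge to it.

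*The tori converge.* There are compact sets $K_n$ exhausting $\mathcal H_\infty$, and embeddings $\psi_n:K_n\to M_n$ converging smoothly to the inclusion. Orient $M_n$ accordingly. The curves $\psi_n(\gamma)$ and $\psi_n(\bar\gamma)$ form a homology basis of the compactified torus $\Sigma_n$.

Choose holomorphic one-forms on $\Sigma_n$ of $L^2$-norm one. Their pullbacks subconverge smoothly on compact sets to a square-integrable holomorphic form on the punctured torus, hence to a multiple of $dz$. The multiple is nonzero, because the norm of a holomorphic form on a torus is determined by its two periods.

After rescaling these forms, we have $\Sigma_n=\Sigma_{S_n}$ with complex $S_n\to S_*$. In flat coordinates normalized at a base point, $\psi_n$ converges locally uniformly to the identity. The end of $M_n$ lies outside $\psi_n(K_n)$, so it converges to $\pi$. After a small translation it equals $\pi$.

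*The data have the form (3).* The Gauss map $g_n$ has a simple zero near $a_*$ and a simple pole near $-a_*$. These account for both zeros of $dw_n$. By Abel's theorem they are points $\pm a_n$, and $a_n\to a_*$.

The periods of $dg_n/g_n$ lie in $2\pi i\mathbf Z$ and converge. So for large $n$ they equal those of the model form $dL$ with parameters $(S_n,a_n)$. The difference of the two forms is then the differential of an elliptic function with at most one simple pole, and therefore vanishes.

The form $dw_n$ is determined by its zeros and by the fact that $dg_n/g_n-dw_n$ is holomorphic at the end. So it is the model form $dw$, and $g_n=C_ng$ for a constant $C_n$.

*The period conditions.* By (1), each horizontal period condition for $M_n$ reads
$$|C_n|^2\,(W_1\pm iW_2)+\overline{(W_1\pm iW_2)}=0 .$$
The periods $W_1\pm iW_2$ are nonzero for large $n$, by Lemma 3. So $|C_n|=1$, and these periods are imaginary. The vertical periods also vanish, so $(S_n,a_n)$ solves (9).

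Hence $(S_n,a_n)=(S_*,a_*)$ for large $n$. The unit factor $C_n$ is a rotation about a vertical axis, so $M_n$ is congruent to $\mathcal H_\infty$. ∎

**Remark 2.** The system (9) makes sense for every $k$. By Theorem 2, the determinant of Proposition 3, evaluated at $\mathcal H_k$, is an analytic function of $k^{-2}\in[0,4)$. It is nonzero at $0$. So (9) is also nondegenerate at $\mathcal H_k$ for all large $k$, and for all $k$ outside a discrete subset of $(1/2,\infty)$.
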